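# Real meromorphic functions whose higher derivatives have real zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a real transcendental meromorphic function and let $k\ge3$. We prove that if $f$ and $f^{(k)}$ have only real zeros, then $f$ is entire and belongs to the Laguerre–Pólya class. If they have finitely many non-real zeros, then $f$ has finite order and finitely many poles. Nothing is assumed about the growth of $f$ or about its poles. Both statements fail for $k=2$.

## 1. Introduction

A meromorphic function in the plane is *real* if it maps $\mathbb R$ into $\mathbb R\cup\{\infty\}$. Let $H$ be the upper half-plane. Let $V_{2\nu}$ be the class of functions $e^{-az^{2\nu+2}}h(z)$, where $a\ge0$ and $h$ is real entire, with only real zeros and of genus at most $2\nu+1$. Put $U_0=V_0$ and $U_{2\nu}=V_{2\nu}\setminus V_{2\nu-2}$. Then $U_0$ is the Laguerre–Pólya class $LP$ of locally uniform limits of real polynomials with real zeros.

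Which real meromorphic functions $f$ are such that $f$ and $f^{(k)}$ have only real zeros, or finitely many non-real zeros?

**Known results.** For entire functions this question goes back to Wiman and Pólya and is solved for all $k\ge2$. If $f\in U_{2\nu}$, then $f^{(k)}$ has at least $2\nu$ non-real zeros (Sheil-Small [SS], Edwards–Hellerstein [EH]). If $f$ has infinite order, then $ff^{(k)}$ has infinitely many non-real zeros (Levin–Ostrovskii [LO] and Bergweiler–Eremenko–Langley [BEL] for $k=2$, Langley [L05] for $k\ge3$).

For functions with poles, Hinkkanen [Hi] determined those for which *all* derivatives have only real zeros. For a single $k\ge3$, the results known to me need strong extra hypotheses:

- $f'$ has finitely many zeros, and the multiplicities of the poles grow at most polynomially [L09];
- a higher derivative has finitely many zeros, and the multiplicities of the non-real poles grow slowly [L12];
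- $f(H)\subset H$ [L17, Theorem 1.4].

Even the case of finitely many zeros and finitely many non-real poles, studied in [HW, Ro, L13], is described in [L17, §1] as not fully solved.

**New results.** We answer the question for every $k\ge3$.

**Theorem.** *Let $f$ be a real transcendental meromorphic function in the plane and let $k\ge3$. Suppose that $f$ and $f^{(k)}$ have finitely many non-real zeros. Then $f$ has finite order and finitely many poles, so $f$ is a real rational function times a function in some $U_{2\nu}$. If $f$ has $n$ distinct poles in $H\cup\mathbb R$, then $f^{(k)}$ has at least $2\nu+2n$ non-real zeros, counted with multiplicity.*

The function $\tan z$ shows that $k=2$ must be excluded. For $k=3$ the bound is attained by $e^z/z$ and by $e^{z^2}$. The next two corollaries are immediate.

**Corollary A.** *Let $f$ be real, transcendental and meromorphic, and let $k\ge3$. Then $f$ and $f^{(k)}$ have only real zeros if and only if $f\in LP$.*

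**Corollary B.** *Let $f$ be real meromorphic with finitely many zeros. Unless $f$ is a rational function times the exponential of a polynomial, $f^{(k)}$ has infinitely many non-real zeros for every $k\ge3$.*

Together with Langley's work on non-real functions [L18], the Theorem shows that finitely many derivatives suffice in Hinkkanen's classification.

**Corollary C.** *Let $f$ be meromorphic in the plane, not necessarily real, and not a polynomial. If $f,f',\dots,f^{(9)}$ have only real zeros, then so do all derivatives of $f$.*

**Method.** As in Langley's paper [L21] on $f''/f'$ and $f''+\omega f$, we use a Levin–Ostrovskii representation of a logarithmic derivative. In it, a factor mapping $H$ into $H$ hardly turns, whereas a transcendental factor turns many times where it is large. This turning forces non-real zeros.

In [L21] the turning is detected by Wiman–Valiron theory, which is unavailable for a factor with arbitrary poles. We measure it on average, by a winding number to which every pole also contributes. This count was suggested by Klein's formula for real plane curves [K].

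## 2. Notation and the factorisation

We write $z=x+iy$, denote discs by $B(a,r)$, and use the notation of Nevanlinna theory [Ha]. A *sector* is a set $\{\varepsilon<\arg z<\pi-\varepsilon\}$. The relation $X\lesssim Y$ means $X\le CY$, where $C$ may depend on $f$, $k$ and other fixed parameters.

Suppose that $\psi\not\equiv0$ is holomorphic in $H$ and $\operatorname{Im}\psi$ does not change sign. The Schwarz–Pick lemma and integration give
$$
\Big|\frac{\psi'}{\psi}\Big|\le\frac1y,\qquad
\Big|\log\Big|\frac{\psi(te^{i\theta})}{\psi(it)}\Big|\Big|\le\log\frac2{\sin\theta},\qquad
\Big|\log\Big|\frac{\psi(it)}{\psi(i)}\Big|\Big|\le|\log t|. \tag{1}
$$
If $\psi$ is also real meromorphic, then $m(r,\psi)+m(r,1/\psi)=O(\log r)$.

**Lemma 1** (after [LO]). *Let $F$ be non-constant and real meromorphic, with finitely many non-real zeros. Then $F'/F=\phi\psi$, where $\phi,\psi$ are real meromorphic, $\operatorname{Im}\psi\ge0$ in $H$, and the following hold.*

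*(a) Every pole and every non-real zero of $F$ is a pole of $\phi$. All but finitely many poles of $\phi$ are poles of $F$, and all are at most double.*

*(b) $\psi$ has no zeros or poles on a real interval where $0<\phi<\infty$.*

*Proof.* For each pair $a<a'$ of consecutive real zeros of $F$ with $aa'>0$, choose $b\in(a,a')$ as follows. Take a pole of $F$ if there is one, and otherwise a point where $|F|$ is maximal. Put
$$\psi(z)=\prod\frac{1-z/b}{1-z/a},$$
an empty product being $1$. The intervals $[a,b]$ are disjoint, so the product converges. For $z\in H$, $\arg\psi(z)$ is the sum of the angles that they subtend at $z$, and so lies in $[0,\pi)$.

Part (a) is clear. The residues of $\psi$ are negative, so $\phi(a)<0$. Also $\psi'(b)>0$, so $\phi(b)=\infty$ or $\phi(b)\le0$. This gives (b). ∎

## 3. A winding number

Let $g$ be real meromorphic with $G=g''\not\equiv0$. In $H$ define
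$$
J(z)=\frac1{iy}\Big(g'(z)-\frac{\operatorname{Im}g(z)}{y}\Big),\qquad R=\frac JG .
$$
Thus $J$ is twice the second divided difference of $g$ at $z,z,\bar z$. It is unchanged if a real linear function is added to $g$. If there is no pole on $[\bar z,z]$, Taylor's formula gives
$$
R(z)=2\int_0^1(1-t)\,\frac{G(z+t(\bar z-z))}{G(z)}\,dt. \tag{2}
$$
So $R$ extends smoothly, with value $1$, to the real points where $G\ne0,\infty$.

With $a=\operatorname{Im}g/y$ we have $J=a_x-ia_y$ and $\Delta a=-2a_y/y$. Hence
$$
\bar\partial J=\frac{\operatorname{Im}J}{y},\qquad \Big|\frac{\bar\partial R}{R}\Big|\le\frac1y. \tag{3}
$$
Away from the poles, $J$ is real analytic and not identically zero. By (3), its lowest homogeneous Taylor term at a zero $z_0\in H$ is annihilated by $\bar\partial$, and so is a multiple of $(z-z_0)^m$. Thus *the zeros of $J$ in $H$ are isolated and have positive index*.

Put
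$$
F_m(w)=2\int_0^1(1-t)(1-t+tw)^m\,dt=\frac{2}{(m+1)(m+2)}\sum_{j=0}^m(m+1-j)w^j .
$$
On $|w|=1$, twice the real part of the last sum is $m+1+|1+w+\dots+w^m|^2$. So $\operatorname{Re}F_m>0$ on the closed unit disc.

Let $n(t)$ be the number of distinct poles of $g$ with $|z|\le t$ and $y\ge0$. Let $\operatorname{wind}(R,t)$ be the increment of $\arg R(te^{i\theta})$ over $0\le\theta\le\pi$, divided by $2\pi$.

**Lemma 2.** *If $G$ has $Z<\infty$ zeros in $H$, then $\operatorname{wind}(R,t)\ge n(t)-Z$ for all $t$ outside a discrete set.*

*Proof.* Computing the divided difference, with $\theta=\arg z$, gives
$$
\begin{aligned}
R&=F_m(e^{-2i\theta})&&\text{for } g=z^{m+2},\ m\ge0,\\
R&=e^{2i\theta}F_{m-1}(e^{2i\theta})&&\text{for } g=z^{-m},\ m\ge1 .
\end{aligned}\tag{4}
$$
For general $g$ and real $x_0$, the Laurent expansion shows that $R(x_0+\rho e^{i\theta})$ tends uniformly to one of these expressions as $\rho\to0$. So along a small semicircle about $x_0$, $\arg R$ increases by $2\pi$ if $x_0$ is a pole, and by $0$ otherwise.

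At a pole $z_0\in H$ of order $m$ we have $R\sim-(z-z_0)/((m+1)iy)$, so the index is $1$. The indices at all other points of the half-disc sum to at least $-Z$. Now apply the argument principle to the half-disc, indented at the real zeros and poles of $G$. ∎

**Lemma 3.** *If $G\in LP$, then $\operatorname{Re}R\ge0$ and $R\ne0$ in $H$.*

*Proof.* If $G$ is a polynomial with real zeros $x_1,\dots,x_m$, then (2) reads
$$R=2\int_0^1(1-t)\prod_j(1-t+tw_j)\,dt,\qquad w_j=\frac{\bar z-x_j}{z-x_j}.$$
This expression is symmetric and affine in each $w_j$, and $|w_j|=1$. By the Grace–Walsh–Szegő coincidence theorem [RS, Ch. 3] it equals $F_m(w)$ for some $|w|\le1$. Taking limits gives $\operatorname{Re}R\ge0$ for $G\in LP$. A zero of $R$ would have positive index, which is now impossible. ∎

From now on $G$ is non-constant and has finitely many non-real zeros. Write
$$M=G'/G=\phi\psi$$
as in Lemma 1. Given $\varepsilon_0\in(0,1)$, call $z\in H$ *tame* if $y\le\varepsilon_0|x|$ and $|\phi'/\phi|\le\varepsilon_0/y$ throughout $B(x,y/\varepsilon_0)$. In particular $\phi$ has no zeros or poles in that disc. Points of $H$ vertically below a tame point are tame.

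**Lemma 4.** *If $\varepsilon_0$ is small enough, then at every tame point*
$$|\arg R|<2\pi/3,\qquad \varepsilon_0\le|R|(1+y|M|)\le1/\varepsilon_0 .$$

*Proof.* Otherwise take a counterexample for each $\varepsilon_0=1/n$, and move it to $i$ by a real affine change of variable. We obtain $G_n$, holomorphic in $B(0,n)$ and normalised by $|G_n(i)|=1$. Moreover $M_n=G_n'/G_n=\phi_n\psi_n$, where $\phi_n/\phi_n(0)\to1$ locally uniformly in $\mathbb C$.

If $\phi_n(0)<0$, put $\chi_n=\phi_n(0)\psi_n$. If $\phi_n(0)>0$, then $\psi_n/\psi_n(0)$ is holomorphic and omits $(-\infty,0]$ in $B(0,n)$, by Lemma 1(b). It therefore tends to $1$ by Schwarz's lemma, and we put $\chi_n=M_n(0)$. In both cases
$$M_n=(1+e_n)\chi_n,\qquad \operatorname{Im}\chi_n\le0\ \text{ in }H,$$
where $e_n$ is real and holomorphic and tends to $0$ locally uniformly in $\mathbb C$.

Pass to a subsequence so that $\kappa_n=|\chi_n(i)|\to\kappa\in[0,\infty]$ and $\chi_n/\kappa_n\to\chi$ locally uniformly in $H$. On bounded subsets of $H$ we have $|\chi_n|\lesssim\kappa_n/y$ by (1), and $\operatorname{Im}e_n=o(y)$. Hence, uniformly on such sets,
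$$\partial_y\log|G_n|=-\operatorname{Im}M_n\ge-o(\kappa_n). \tag{5}$$

Suppose that $\kappa<\infty$. Then the $G_n$ are locally bounded in $H$, and hence in $\mathbb C$ by (5) and symmetry. A subsequence converges to a real entire function with only real zeros, whose logarithmic derivative has non-positive imaginary part in $H$. Such a function is in $LP$, by Chebotarev's representation [Le, Ch. VII]. So Lemma 3 applies to the limit, and $R_n(i)$ converges by (2).

Suppose that $\kappa=\infty$. By (2),
$$R_n(i)=\frac1{2G_n(i)}\int_i^{-i}(\zeta+i)G_n(\zeta)\,d\zeta .$$
Either $\operatorname{Im}\chi<0$ in $H$, or $\chi\equiv\pm1$. In the first case integrate along the vertical segment. In the second use the polygon with vertices $i$, $i\mp1$, $-i\mp1$, $-i$.

At distance $s\le1/2$ from either end of the path, $|G_n|\le e^{-\delta\kappa_ns}$ for a fixed $\delta>0$. On the rest of the path $|G_n|\le e^{-\delta\kappa_n/3}$, by (5). The end at $-i$ contributes $O(\kappa_n^{-2})$. At the end $i$, rescale by $\kappa_n$ and use dominated convergence. This gives $\kappa_nR_n(i)\to1/(i\chi(i))$.

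In both cases $R_n(i)(1+|M_n(i)|)$ has a finite non-zero limit with non-negative real part. This is a contradiction. ∎

Fix such an $\varepsilon_0$.

## 4. The main inequality

We shall once need to modify $R$. Call a function $\widetilde R$ on $\{y\ge0,\ |z|\ge r_0\}$, where $r_0\ge1$, *admissible* if:

1. it is smooth and non-zero off a locally finite set, near whose points it equals $R$;
2. $|\bar\partial\widetilde R/\widetilde R|\lesssim1/y$;
3. $\widetilde R=R$ at tame points;
4. $\operatorname{wind}(\widetilde R,t)\ge n(t)-O(1)$ for $t$ outside a discrete set.

By Section 3, $R$ itself is admissible. Put $\mathcal A_r=\{z\in H:r\le|z|\le2r\}$.

**Proposition 5.** *If $\phi$ is transcendental and $\widetilde R$ is admissible, then for all large $r$*
$$
T(r,\phi)\lesssim\frac1{r^2}\iint_{\mathcal A_r}\log^+\big(|\widetilde R|(1+y|M|)\big)\,dx\,dy .
$$

*Proof.* **Step 1: tame arcs.** By convexity, $S(r)=(T(r,\phi)-T(1,\phi))/\log r$ is non-decreasing, and it tends to infinity. By Borel's lemma, $S(re^{1/S(r)})\le2S(r)$ outside a set of finite logarithmic measure. Fix a large $r$ outside this set, and write $S=S(r)$ and $T=T(r,\phi)$. Then $T(re^{1/S},\phi)\lesssim T\asymp S\log r$.

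Let $a$ run over the zeros and poles of $\phi$ in $|z|\le re^{1/(2S)}$, with multiplicity. There are $O(ST)$ of them. The differentiated Poisson–Jensen formula gives
$$\Big|\frac{\phi'}{\phi}(z)\Big|\lesssim\frac{S^2T}{r}+\sum_a\frac1{|z-a|}\qquad\text{for }|z|\le re^{1/(4S)}.$$
With a large constant $C_1$, define for $r_0\le t\le r$
$$
\omega(t)=C_1\Big(\frac{S^2T}{r}+\frac St+\sum_a\frac1{|t-|a||}\Big),\qquad \alpha(t)=\frac{\varepsilon_0}{2t\omega(t)} .
$$
Then $|\phi'/\phi|\le\omega(t)$ on $B(\pm t,1/\omega(t))$. So $te^{i\theta}$ is tame on the two *end arcs* $0<\theta\le\alpha(t)$ and $\pi-\alpha(t)\le\theta<\pi$. Also $|\omega'|\le\omega^2$, so $t|\alpha'(t)|\lesssim1$.

For each $a$,
$$\int_1^r\Big(\frac t{|t-|a||}\Big)^{1/2}\frac{dt}t\lesssim1+\log^+\frac r{\max(1,|a|)} .$$
The right-hand sides sum to $O(ST)$. Since the square root is subadditive, $\int_{r_0}^r(t\omega)^{1/2}\,dt/t\lesssim S^2\log r$. Concavity of the logarithm now yields
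$$\int_{r_0}^r\log\frac1{\alpha(t)}\,\frac{dt}t\lesssim\log r\,\log S=o(T). \tag{6}$$

**Step 2: a differential inequality.** Put
$$\ell(te^{i\theta})=\log^+|t\psi(it)\phi(te^{i\theta})|,\qquad \lambda=\log|\widetilde R|+\ell .$$
By (1),
$$\lambda=\log\big(|\widetilde R|(1+y|M|)\big)+O\big(\log(2/\sin\theta)\big). \tag{7}$$
Define
$$I_1(t)=\int_{\alpha(t)}^{\pi-\alpha(t)}\lambda(te^{i\theta})\,d\theta,\qquad I_2(t)=\int_0^\pi\ell(te^{i\theta})\,d\theta .$$
The integrands have finitely many singularities in $r_0\le|z|\le r$, all at worst logarithmic. So $I_1,I_2$ are continuous on $[r_0,r]$ and locally Lipschitz off a finite set.

By Lemma 4, the end arcs contribute $O(1)$ to the winding number. In polar coordinates, condition 2 gives
$$\partial_\theta\arg\widetilde R=t\,\partial_t\log|\widetilde R|+O(1/\sin\theta).$$
Therefore, for almost every $t$,
$$2\pi n(t)\le\int_\alpha^{\pi-\alpha}t\,\partial_t\log|\widetilde R|\,d\theta+O(\log(1/\alpha)).$$

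On the end arcs $|t\,\partial_t\ell|\le t\omega+2$, so they contribute $O(1)$ to $tI_2'$. The terms of $tI_1'$ coming from the moving limits are $O(\log(1/\alpha))$, by Lemma 4, (7) and $t|\alpha'|\lesssim1$. Hence
$$2\pi n(t)+tI_2'(t)\le tI_1'(t)+O(\log(1/\alpha(t))).$$

**Step 3: integration.** Integrate with respect to $dt/t$ over $[r_0,r]$. The values $I_j(r_0)$ are bounded independently of $r$. By (1) and symmetry, $I_2(r)\ge\pi m(r,\phi)-O(1)$. By Lemma 1(a),
$$N(r,\phi)\le2\int_{r_0}^r n(t)\,\frac{dt}t+O(\log r).$$
With (6) and (7) we obtain
$$(\pi-o(1))\,T(r,\phi)\le\int_0^\pi\log^+\big(|\widetilde R|(1+y|M|)\big)(re^{i\theta})\,d\theta .$$
For an arbitrary large $r$, average this over the non-exceptional radii in $[r,2r]$. ∎

## 5. Estimates from normal families

From now on $f$ and $k$ are as in the Theorem. We apply Sections 3 and 4 to $g=f^{(k-2)}$, so that $G=f^{(k)}$. Put
$$L=\frac{f'}f,\qquad E=\frac f{f^{(k)}},\qquad u=\frac12\log\Big(1+\frac{|E|^2}{y^{2k}}\Big).$$

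We use the following theorem of Bergweiler and Langley [BL]. *Let $k\ge2$, and let $F$ run over the meromorphic functions in a domain such that $F$ and $F^{(k)}$ have no zeros. Then the functions $F'/F$ form a normal family.*

**Lemma 6.** *There is a compact set $K\subset H$ such that in $H\setminus K$*
$$(1+y|L|)\,y^{j-k}|f^{(j)}/G|\lesssim e^u\qquad(0\le j<k), \tag{8}$$
$$1+y|L|\lesssim1+y|M|\lesssim1+y|L|+u, \tag{9}$$
*and $|\Delta u|\lesssim y^{-2}$.*

*Proof.* For $z$ outside a compact subset of $H$, the function $F(\zeta)=f(z+y\zeta/2)$ and its $k$th derivative have no zeros in the unit disc. Take any sequence $F_n$ of such functions, with associated functions $L_n,E_n,M_n$. It suffices to obtain uniform bounds at $\zeta=0$ along a subsequence. So assume that $L_n$ converges spherically, locally uniformly.

Suppose that the limit is finite at $0$. Then each $F_n^{(j)}/F_n$ is uniformly bounded near $0$, which gives (8). In particular $1/E_n$ is bounded and zero-free there, so $|E_n'(0)/E_n(0)|\lesssim1+\log^+|E_n(0)|$. Since $M_n=L_n-E_n'/E_n$, (9) follows.

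Otherwise $Q_n=1/L_n$ converges near $0$ to a holomorphic $Q$ with $Q(0)=0$. The zeros of $Q_n$ are poles of $F_n$, and $Q_n'<0$ there. By Hurwitz's theorem $Q'(0)\le0$; this is trivial if $Q\equiv0$. The functions $\Psi_j=Q_n^jF_n^{(j)}/F_n$ satisfy
$$\Psi_0=1,\qquad \Psi_{j+1}=Q_n\Psi_j'+(1-jQ_n')\Psi_j. \tag{10}$$
So $\Psi_j$ converges near $0$, and the limit at $0$ is $\prod_{l<j}(1-lQ'(0))\ge1$. Now (8) and (9) follow from
$$F_n^{(j)}/F_n^{(k)}=Q_n^{k-j}\Psi_j/\Psi_k,\qquad M_n/L_n=\Psi_{k+1}/\Psi_k .$$

In either case $E_n$ or $1/E_n$ is uniformly bounded near $0$, so the spherical derivative of $E_n$ at $0$ is bounded. With $u_*=\log(|E|/y^k)$, this says that
$$\frac{e^{u_*}}{1+e^{2u_*}}\Big|\frac{E'}E\Big|\lesssim\frac1y .$$
The last assertion now follows from
$$\Delta u=\frac{e^{2u_*}}{1+e^{2u_*}}\,\frac k{y^2}+\frac{2e^{2u_*}}{(1+e^{2u_*})^2}\,|\nabla u_*|^2 .\qquad∎$$

By (8), (9) and the definition of $R$,
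$$\log^+\big(|R|(1+y|M|)\big)\lesssim1+u\quad\text{in }H\setminus K. \tag{11}$$

Multiply $u$ by a smooth cut-off vanishing near $K$, and enlarge $K$ so that $u$ is unchanged outside it. Then $u\ge0$ is smooth and $|\Delta u|\le Cy^{-2}$ in all of $H$.

**Lemma 7.** *(a) The function $\log(1+u)$ is Lipschitz for the hyperbolic metric. In particular $1+u(z)\asymp1+u(i|z|)$ in sectors, and $u(z)\lesssim(|z+i|^2/y)^{C'}$ in $H$ for some $C'$.*

*(b) There is $c\ge0$ such that $u=cy+o(|z|)$ as $z\to\infty$ in sectors, and $u\ge c(y-1)-C\log y$ for $y\ge1$.*

*(c) For $0<a\le2r$,*
$$\int_{-2r}^{2r}u(x+ia)\,dx\lesssim r\big(u(ir)+\log(4r/a)\big).$$

*Proof.* In the half-plane $y>a$, the function $\log(y/a)$ is positive and has Laplacian $-y^{-2}$. So the Green potential of $|\Delta u|$ there is at most $C\log(y/a)$. Hence there is a harmonic function $h_a$ in $y>a$ with
$$|u-h_a|\le C\log(y/a).$$
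The Phragmén–Lindelöf principle gives $h_a\ge0$.

Harnack's inequality for $h_{y/2}$ gives $u\lesssim1+u(z)$ on $B(z,y/4)$. The interior gradient estimate then gives $|\nabla u|\lesssim(1+u)/y$, which is (a). Part (b) follows from the Poisson representation of $h_1$. Part (c) follows from that of $h_a$ at $4ir$, together with (a). ∎

## 6. Taylor polynomials

Let $P_z$ be the Taylor polynomial of $f$ at $z$ of degree at most $k-1$. For a polynomial $P$ of degree less than $k$, let $\operatorname{Im}P$ be obtained by taking imaginary parts of the coefficients. Let $\|P\|_z$ be the sum of the moduli of the coefficients of $\zeta\mapsto P(x+y\zeta)$. Then $\|P\|_z\asymp\sum_jy^j|P^{(j)}(z)|$.

The value $J(z)$ depends only on $P_z$, and does so real-linearly. It vanishes if $P_z^{(k-2)}$ is a real polynomial. Hence
$$|R(z)|\lesssim\frac{\|P_z-P\|_z}{y^k|G(z)|}\quad\text{if }\deg P<k\text{ and }P^{(k-2)}\text{ is real}. \tag{12}$$

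We have
$$\frac{d}{dz}P_z(w)=\frac{P_z(z)}{E(z)}\,\frac{(w-z)^{k-1}}{(k-1)!}.$$
Fix $z_0=x_0+iy_0\in H$ and put $\zeta=(z-x_0)/y_0$. If $z,z'$ lie on a path $\gamma\subset H$ avoiding the zeros and poles of $f$, Gronwall's inequality gives
$$
\|P_z-P_{z'}\|_{z_0}\le(e^{CI}-1)\|P_{z'}\|_{z_0},\qquad I=\int_\gamma|\zeta+i|^{2k}\frac{y_0^k}{|E|}\,|d\zeta|, \tag{13}
$$
with $C$ depending only on $k$.

The next lemma says that $P_z$ is nearly real where $u$ is much larger than $cy$. The proof constructs a path to the real axis, in the spirit of [LRW].

**Lemma 8.** *Let $0<\eta\le1/(2k)$. If $y_0\ge1$ and $z_0$ is not a pole, then*
$$\|\operatorname{Im}P_{z_0}\|_{z_0}\le C_\eta\, e^{-(1-\eta)(u(z_0)-cy_0)}\|P_{z_0}\|_{z_0}.$$

*Proof.* We may assume that $A=u(z_0)-cy_0$ is large. A point where $u$ is large lies outside $K$, and there $E\ne0,\infty$ and $u_*\le u\le u_*+1$. By Lemma 7(a), there is $\sigma\in(0,1/2)$ such that
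$$u(z')\ge(1-\eta)u(z)-1\quad\text{for }|z'-z|\le\sigma y. \tag{14}$$
Put $\tau=\operatorname{Im}\zeta=y/y_0$ and
$$W=\log(|E|/y_0^k)-cy-\tau-A+3 .$$
Then $W(z_0)\ge1$, and
$$u_*\ge W+A-3+\tau-k\log\tau. \tag{15}$$

**The path.** Suppose that $z_j\in H\setminus K$ and $W(z_j)>0$. By (14) and (15), $u$ is large on the disc $|z-z_j|\le\sigma y_j$. So this disc misses $K$, and $W$ is harmonic on it.

By strict concavity, the mean of $1+\sqrt\tau$ over the boundary circle is $1+\vartheta\sqrt{\tau_j}$, where $\vartheta<1$ depends only on $\sigma$. The mean of $W$ is $W(z_j)$. So the circle contains a point $z_{j+1}$ with
$$
\frac{W(z_{j+1})}{1+\sqrt{\tau_{j+1}}}\ge\frac{W(z_j)}{1+\vartheta\sqrt{\tau_j}}\ge e^{\beta s_j}\frac{W(z_j)}{1+\sqrt{\tau_j}},\qquad s_j=\min(1,\sqrt{\tau_j}),
$$
where $\beta>0$ depends only on $\sigma$.

Let $\gamma$ be the polygon through $z_0,z_1,\dots$, and put $t_j=s_0+\dots+s_{j-1}$. Since $\tau_j/|\zeta_j+i|\le s_j$, we have
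$$W(z_j)\ge\tfrac12e^{\beta t_j},\qquad|\zeta_j+i|\le2e^{t_j}. \tag{16}$$

**It ends on the real axis.** In this paragraph only, constants may depend on $z_0$. By Lemma 7(b), $W<0$ at all distant points of any sector. So for each $\varepsilon>0$ we have $\tau_j/|\zeta_j+i|\le\varepsilon s_j$ whenever $|\zeta_j|$ is large enough. It follows that
$$\log|\zeta_j+i|\le\varepsilon t_j+O_\varepsilon(1).$$
By (15), (16) and Lemma 7(a), $e^{\beta t_j}\lesssim(|\zeta_j+i|^2/\tau_j)^{C'}$. Taking $\varepsilon$ small gives $\tau_j\lesssim e^{-2\beta't_j}$ for some $\beta'>0$. Hence
$$\sum\tau_j\lesssim\sum s_je^{-\beta't_j}<\infty .$$
So $\gamma$ has finite length and tends to a real point $x_*$.

**The integral.** On $[z_j,z_{j+1}]$, (14) and (15) give
$$y_0^k/|E|=\tau^{-k}e^{-u_*}\lesssim\tau_j^{-\eta k}e^{-(1-\eta)(A+W(z_j))}.$$
This segment has $\zeta$-length $\sigma\tau_j$, and $\tau_j^{1-\eta k}\lesssim s_je^{t_j}$. Since $t_{j+1}-t_j=s_j\le1$, (16) shows that the integral in (13) satisfies
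$$I\lesssim e^{-(1-\eta)A}\sum_js_j\exp\big((2k+1)t_j-\tfrac14e^{\beta t_j}\big)\lesssim e^{-(1-\eta)A}.$$
By (13), $f$ is bounded on $\gamma$, so $x_*$ is not a pole. The polynomial $P_{x_*}$ is real, and (13) gives the assertion. ∎

## 7. The factor $\phi$ is rational

Suppose, for a contradiction, that $\phi$ is transcendental. Proposition 5, (11) and Lemma 7(c) give $T(r,\phi)\lesssim1+u(ir)$. Therefore
$$u(ir)/\log r\to\infty. \tag{17}$$

### Step 1. An asymptotic polynomial

By (17) and Lemma 7(a), $1/E$ tends to zero faster than any power of $|z|$ in every sector. Apply (13), with $z_0=i$, along the imaginary axis and along circular arcs. It shows that $P_z$ tends to a single polynomial $p\not\equiv0$ as $z\to\infty$ in any sector.

Let $D=\deg p\le k-1$, so that $\|p\|_z\asymp|z|^D$ for large $|z|$. Applied to the vertical ray above $z$, (13) gives
$$
\|P_z-p\|_z\lesssim I(z)\|p\|_z,\qquad I(z)=\int_1^\infty\frac{\tau^{2k}y^k}{|E(x+i\tau y)|}\,d\tau, \tag{18}
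$$
provided that $I(z)\lesssim1$ and the ray avoids the zeros and poles of $f$. In particular $y|L|\lesssim1$ far out in sectors.

We record what happens *if $c>0$*. By Lemma 7(b), $\log|E|$ is positive and harmonic in some half-plane $y>Y$, and $\log|E(iy)|\sim cy$. By the Poisson representation,
$$V=\log|E|-c(y-Y)$$
is non-negative and harmonic there. Thus $I(z)\lesssim y^ke^{-cy}$. Take $Y$ large. Then (18), (9) and Lemma 7(a) give, for $y>Y$,
$$
|f|\asymp|z|^D,\quad y|L|\lesssim1,\quad \log(1+y|M|)\lesssim\log|z|,\quad V=u-cy+O(\log y). \tag{19}
$$
Moreover, (12) and (18) give
$$|R|\lesssim e^V\quad\text{for }y>Y,\text{ if }p^{(k-2)}\text{ is real}. \tag{20}$$

### Step 2. The polynomial $p$ is not real

Suppose that $p$ is real. We first show that, as $z\to\infty$ in sectors,
$$\log^+\big(|R|(1+y|M|)\big)=o(u).$$
By (9), $1+y|M|\lesssim1+u$ there. If $c>0$, use (20) and Lemma 7(b). If $c=0$, then (12), (8) and Lemma 8 give
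$$|R|\lesssim e^u\,\|\operatorname{Im}P_z\|_z/\|P_z\|_z\lesssim e^{\eta u}$$
for every small $\eta$, as required.

The part of $\mathcal A_r$ outside a wide sector is controlled by (11) and Lemma 7(c). So Proposition 5 yields
$$T(r,\phi)=o(u(ir)). \tag{21}$$

Apply Lemma 1 to the real function $f/p$, and write $L-p'/p=\phi_1\psi_1$. By Lemma 1(a), (1) and (9),
$$N(r,\phi_1)\le2N(r,\phi)+O(\log r),\qquad m(r,\phi_1)\le m(r,\phi)+O(\log r).$$

By (17), there are arbitrarily large $r$ with $u(is)\ge u(ir)$ for all $s\ge r$. Take such an $r$, and let $|z|=r$ and $\pi/4\le\arg z\le3\pi/4$. Lemma 7(a) and (17) give $I(z)\lesssim e^{-\delta u(ir)}$ with a fixed $\delta>0$. By (18), $|L-p'/p|\lesssim e^{-\delta u(ir)}$ on this arc. Hence
$$u(ir)\lesssim m(r,1/\phi_1)+\log r\lesssim T(r,\phi)+\log r .$$
This contradicts (17) and (21).

### Step 3. We have $c>0$, and $p^{(k-2)}$ is not real

Since $p$ is not real, $\|\operatorname{Im}P_{ir}\|_{ir}\gtrsim r^{-k}\|P_{ir}\|_{ir}$. Lemma 8 gives $u(ir)\le cr+O(\log r)$. So $c>0$ by (17), and $V(ir)=O(\log r)$.

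Suppose that $p^{(k-2)}$ is real. Since $V\ge0$ is harmonic, the Poisson representation gives
$$\int_{-2r}^{2r}V(x+iy)\,dx\lesssim rV(4ir)\lesssim r\log r\qquad(Y<y\le2r).$$
By (19) and (20), the part $y>Y$ of $\mathcal A_r$ contributes $O(r^2\log r)$ to the integral in Proposition 5 with $\widetilde R=R$. By (11) and Lemma 7(c), the part $y\le Y$ contributes $O(r^2)$. So $T(r,\phi)=O(\log r)$, a contradiction.

Consequently $d=\deg\operatorname{Im}p\ge k-2$, and
$$b=D-d\in\{0,1\}.$$

### Step 4. Estimates at logarithmic height

Write $\mu(z)=cy/\log|z|$. We claim that, for each fixed $\mu_1$,
$$V(z)\le(b+o(1))\log|z|\quad\text{as }z\to\infty\text{ with }\tfrac13\le\mu(z)\le\mu_1. \tag{22}$$

Suppose instead that $V(z)\ge(b+\varepsilon)\log|z|$ along a sequence of such points. By Harnack's inequality, $(y-Y)V$ is non-decreasing on vertical lines. So for $\tau\ge1$ we have $V(x+i\tau y)\ge(b/\tau)\log|z|$, and hence
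$$\log|E(x+i\tau y)|\ge\Big(\frac\tau3+\frac b\tau\Big)\log|z|-cY .$$
Since $b\in\{0,1\}$, we have $\tau/3+b/\tau\ge b+1/7$. Thus $I(z)=o(|z|^{-b})$, and (18) gives $\|P_z-p\|_z=o(|z|^d)$. It follows that
$$\|\operatorname{Im}P_z\|_z/\|P_z\|_z\asymp|z|^{-b}.$$
But $u-cy\ge(b+\varepsilon-o(1))\log|z|$ by (19). For small $\eta$ this contradicts Lemma 8, and (22) is proved.

Now consider the functions
$$\zeta\mapsto \frac{V(x+c^{-1}\zeta\log|x|)}{\log|x|},\qquad x\to\pm\infty .$$
By (22) and Harnack's inequality, every sequence of them has a subsequence converging to a harmonic function $v$ in $H$, with $0\le v\le1$ for $\operatorname{Im}\zeta>1/3$. The Poisson formula for that half-plane gives
$$|\nabla v|\le\frac1{\pi(\operatorname{Im}\zeta-1/3)}<0.69\qquad\text{for }\operatorname{Im}\zeta\ge0.8 .$$
Hence $|\nabla V|\le0.69c$ at distant points with $0.8\le\mu\le2$.

This bound persists vertically above those points. Indeed $|\nabla V|\le V/(y-Y)$, and this majorant is non-increasing on vertical lines and at most $c/2+o(1)$ where $\mu=2$.

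Let $\mathcal B$ be the band $\{0.8\le\mu(z)\le0.9,\ |z|\ge r_0\}$, with $r_0$ large. Since $M=L-E'/E=L+ic-(V_x-iV_y)$, we obtain
$$|M-ic|\le0.7c\quad\text{on the upward vertical ray from each }z\in\mathcal B. \tag{23}$$
By (22), $M$ is also bounded on $B(z,y/2)$, so $M'=O(1/y)$ on $B(z,y/4)$. Therefore, as $z\to\infty$ in $\mathcal B$, the ratio $G(z+is)/G(z)$ has modulus at most $e^{-0.3cs}$ for $s\ge0$, and equals $e^{isM(z)}+o(1)$ for bounded $s$.

By (18), $f-p$ and its first $k-1$ derivatives tend to $0$ along the ray. Integrating $(f-p)^{(k)}=G$ along it gives
$$(f-p)^{(k-1)}(z)=\Big(\frac1{M(z)}+o(1)\Big)G(z),\qquad (f-p)^{(k-2)}(z)=O(|G(z)|).$$
The real part of the polynomial $p$ contributes nothing to $J$. Its imaginary part contributes $O(|z|^{d-k+2})$ to $iyJ$. This is $O(|z|^{d-1})$ **because $k\ge3$**. On the other hand, (19) and (22) give
$$|G|=|f/E|\ge|z|^{d-0.9-o(1)}\quad\text{in }\mathcal B.$$
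So $iyR=1/M+o(1)$, that is, $-yR=i/M+o(1)$. By (23), for large $r_0$,
$$|\arg(-yR)|<\pi/3\quad\text{and}\quad|yR|\asymp1\qquad\text{in }\mathcal B. \tag{24}$$

### Step 5. The contradiction

Choose a smooth $\kappa:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0.82]$ and to $0$ on $[0.88,\infty)$. For $|z|\ge r_0$ define, using the principal power,
$$
\widetilde R=\begin{cases}R,&\mu\le0.8,\\ -y^{-1}(-yR)^{\kappa(\mu)},&0.8\le\mu\le0.9,\\ -y^{-1},&\mu\ge0.9.\end{cases}
$$
This function is admissible when $r_0$ is large:

- Conditions 1 and 2 follow from (3), (24) and the bound $|\nabla\mu|\lesssim1/y$ in $\mathcal B$.
- A distant tame point with $\mu\ge0.8$ would lie vertically above, or coincide with, a distant tame point of $\mathcal B$. Lemma 4 and (24) rule this out. This gives condition 3.
- All poles of $f$ in $H$ lie in $y\le Y$, and $\widetilde R$ has no zeros or singularities where $\mu\ge0.8$. So the proof of Lemma 2, applied to a half-annulus, gives condition 4.

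Where $\mu\ge0.8$, the integrand in Proposition 5 is $O(\log r)$, by (19) and (24). The rest of $\mathcal A_r$ lies in a strip of height $O(\log r)$. By (11), Lemma 7(c) and $u(ir)=O(r)$, it contributes $O(r^2\log r)$. Hence $T(r,\phi)=O(\log r)$. This contradiction proves that $\phi$ is rational.

## 8. Completion of the proofs

**Finite order and finitely many poles.** By Lemma 1(a), $G$ has finitely many poles, and so has $f$.

All but finitely many zeros $a$ of $G$ are poles of $\psi$. By Chebotarev's representation, the residues $-r_a$ of $\psi$ satisfy $\sum r_a/a^2<\infty$. Since $|\phi(a)|r_a\ge1$ and $\phi$ is rational, the numbers $1/r_a$ grow at most polynomially in $|a|$. So do the multiplicities $|\phi(a)|r_a$. Thus the zeros of $G$ have finite exponent of convergence.

Write $G=\Pi e^h$, with $\Pi$ of finite order and $h$ entire. Then
$$m(r,h')\le m(r,\phi\psi)+O(\log r)=O(\log r).$$
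So $h$ is a polynomial. Hence $G$, and with it $f$, has finite order.

**The number of non-real zeros.** Write $f$ as a real rational function times $f_0\in U_{2\nu}$, where $f_0(0)\ne0$. Let $a_j$ be the zeros of $f_0$. We claim that, as $z\to\infty$ in sectors,
$$L\sim z^{2\nu}\chi(z)\quad\text{and}\quad|zL|\to\infty,\qquad\text{where }\operatorname{Im}\chi\le0\text{ in }H. \tag{25}$$
Hadamard's factorisation gives $L=z^{2\nu}\chi_0+O(|z|^{2\nu-1})$, where
$$\chi_0(z)=-az+a'+\sum_ja_j^{-2\nu}\Big(\frac1{z-a_j}+\frac1{a_j}\Big),\qquad a\ge0,\ a'\in\mathbb R .$$
If $a>0$ or $\sum a_j^{-2\nu}=\infty$, then $-y\operatorname{Im}\chi_0(iy)\to\infty$. By (1), we may take $\chi=\chi_0$.

Otherwise $f$ is a rational function times $e^q\Pi_1$, where $q$ is a real polynomial of degree at most $2\nu+1$. Here $\Pi_1$ is a product of primary factors of genus $2\nu-1$, and $\Pi_1=1$ if $\nu=0$. In sectors $\Pi_1'/\Pi_1=o(|z|^{2\nu-1})$.

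- If $\deg q=2\nu+1$, then (25) holds with $\chi$ a real constant.
- If not, then $\nu\ge1$ because $f$ is transcendental. Since $f_0\notin V_{2\nu-2}$, $q$ has degree $2\nu$ and positive leading coefficient. So (25) holds with $\chi$ a positive multiple of $1/z$.

By (25), Cauchy's estimates and the recursion (10), we have $f^{(j)}/f\sim L^j$ in sectors. Hence $R\sim1/(iyL)$ there.

Since $\phi$ is rational, there is $\alpha>0$, with $2\nu\alpha<\pi/6$, such that all distant points of $H$ within angle $\alpha$ of the real axis are tame. Let $t$ be large. On $\alpha\le\theta\le\pi-\alpha$, a continuous argument of $R(te^{i\theta})$ is
$$-2\nu\theta-\arg(i\chi)+o(1),\qquad\text{where }|\arg(i\chi)|\le\pi/2 .$$
At $\theta=\alpha$ this is the principal value. At $\theta=\pi-\alpha$ it is the principal value minus $2\pi\nu$. On the end arcs $|\arg R|<2\pi/3$. So $\operatorname{wind}(R,t)=-\nu$.

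Lemma 2 now shows that $f^{(k)}$ has at least $\nu+n$ zeros in $H$. The Theorem follows by symmetry. ∎

**Proof of Corollary C.** Suppose first that $f$ is not a constant multiple of a real function. By [L18, Theorem 1.3], such a function for which $f,\dots,f^{(9)}$ have only real zeros is of the form $(az+b)^m$ with $m\in\mathbb Z$, or $(az+b)/(cz+d)$, or $e^{az+b}-c$. As $f$ is not a polynomial, its derivatives have no zeros.

So assume that $f$ is real. If $f$ is transcendental, use Corollary A.

If $f$ is rational, apply Lemma 2 to $g=f$. The Laurent expansion at infinity and (4) show that, for large $t$, $\operatorname{wind}(R,t)$ is $1$ if $f'$ is bounded at infinity, and $0$ otherwise. Since $Z=0$ and $f$ has a pole, $f'$ is bounded at infinity and has exactly one pole in $H\cup\mathbb R$.

After a real affine change of variable, $f'$ is therefore $P/z^j$ or $P/(z^2+1)^j$. Here $P$ has only real zeros, and its degree $m$ is at most that of the denominator. Both classes are closed under differentiation. For the first, substitute $z=1/w$ and apply Rolle's theorem to the resulting polynomial. For the second, if $m<2j$, the new numerator has degree at most $m+1$ and has $m+1$ real zeros by Rolle's theorem. If $m=2j$, it has degree at most $m$ and at least $m-1$ real zeros, so again all its zeros are real. ∎

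**Remark.** The hypothesis $k\ge3$ was used only in Step 4 of Section 7. So for $k=2$ the proof gives a dichotomy. Either the conclusions of the Theorem hold, or there are $c>0$ and a non-real polynomial $p$ of degree at most one such that $f(z)=p(z)(1+O(y^2e^{-cy}))$ as $y\to+\infty$, uniformly in $x$. We do not classify the functions of the second kind, which include $\tan z$.
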